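\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\HH}{\mathsf H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title{Tutte's invariant approach for 3-stack-sortable permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the permutations that are sorted by three passes through a stack. Their generating function is determined by an equation with two catalytic variables, which resembles those of quadrant walks but is quadratic in the unknown series. We adapt the method of invariants and conformal gluing to this nonlinear setting, and prove that the number of such permutations of length $n$ is asymptotic to $C\mu^n/(n^3\log^2n)$. This establishes the form conjectured by Defant, Elvey Price and Guttmann, determines both of its exponents, and shows that the generating function is not D-finite.
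\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Three passes through a stack}
The stack-sorting map $\mathsf s$ fixes the empty word, and acts on a word $\pi m\pi'$ of distinct integers with largest letter $m$ by
\[
\mathsf s(\pi m\pi')=\mathsf s(\pi)\,\mathsf s(\pi')\,m .
\]
A permutation is $k$-stack-sortable if its image under $\mathsf s^k$ is increasing. For $k=1$ these permutations are counted by the Catalan numbers \cite{Knuth}. For $k=2$, West \cite{West} conjectured and Zeilberger \cite{Zeil} proved the formula $2(3n)!/((n+1)!(2n+1)!)$. This paper deals with the case $k=3$, that is, with the sequence
\[
(W_n)_{n\geq1}=1,\,2,\,6,\,24,\,114,\,606,\dots
\]

No formula is known for $W_n$. Defant \cite{D20} found an algorithm that computes it in polynomial time. The growth rate $\mu=\lim W_n^{1/n}$ exists and satisfies $9.4854\leq\mu<12.54$, see \cite{DEG} for the lower bound and \cite{D17,Bona} for the upper one. To our knowledge, these bounds are the most precise asymptotic results proved so far. From the first thousand terms, Defant, Elvey Price and Guttmann \cite{DEG} conjectured that
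\begin{equation}\label{eq:conj}
W_n\sim \frac{C\mu^n}{n^{\alpha+1}\log^{\nu}n},\qquad \mu\approx9.6996,\quad \alpha=2\pm0.25 .
\end{equation}
Assuming $\alpha=2$, they estimated $\nu=3\pm1$.

\subsection{Generating function}
Our only combinatorial input is \cite[Theorem 2.1]{DEG}. It states that the equation
\begin{equation}\label{eq:main}
Q=t(1+x)^2(1+y)^2+t(1+x)\frac{Q-A}{y}\Big((1+y)^2+y\,\frac{Q-B}{x}\Big)+t(1+x)yQ,
\end{equation}
where $A=Q(t,x,0)$ and $B=Q(t,0,y)$, has a unique solution $Q(t,x,y)\in\mathbb Z[x,y][[t]]$, and that
\[
W(t):=\sum_{n\geq1}W_nt^n=Q(t,0,0).
\]
By induction, $[t^n]Q$ has non-negative coefficients and degree at most $n+1$ in each of $x$ and $y$. As observed in \cite{DEG}, equation \eqref{eq:main} falls outside the existing theories, which require either a single catalytic variable \cite{BMJ} or linearity in $Q$.

\subsection{Main result}

\begin{thm}\label{thm:main}
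There is a constant $C>0$ such that, as $n\to\infty$,
\[
W_n\sim\frac{C\,\mu^n}{n^3\log^2n}.
\]
\end{thm}

\begin{cor}\label{cor:main}
The series $W(t)$ is not D-finite, and in particular not algebraic. Moreover $W_{n-1}W_{n+1}>W_n^2$ for all large $n$.
\end{cor}

We add a few comments on these statements and their proofs.
\begin{itemize}
\item Theorem~\ref{thm:main} proves the form \eqref{eq:conj}, with $\alpha=\nu=2$. The second part of the corollary proves, for large $n$, B\'ona's conjecture that $(W_n)$ is log-convex (see \cite[Section 6.2]{DEG}). We characterize $\mu$ and $C$, but we obtain neither closed forms nor numerical values for them.
\item The method comes from the work of Franceschi and Raschel \cite{FR} on reflected Brownian motion, which builds on \cite{Tutte,BBMR,FIM}. One separates the variables on the zero set of a kernel, and identifies the resulting invariants by means of a conformal gluing function. Here the kernel contains the unknown series, so its zero set is unknown too. We show that the variables still separate approximately near the critical point. The square root of the approximate invariant serves as gluing function. Its inverse behaves like $\frac w\pi\log\frac1w$, and this is the origin of the logarithm in Theorem~\ref{thm:main}.
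\item For positive nonlinear equations with one catalytic variable, the factor $n^{-5/2}$ is universal under mild assumptions \cite{DNY,CC}. The proof of Contat and Curien \cite{CC} relies on a one-dimensional random walk with $3/2$-stable behaviour, and a two-dimensional analogue appears below. The factor $n^{-3}\log^{-2}n$ was met before in an exactly solvable model of forested maps \cite{BMC}.
\end{itemize}

Section~\ref{sec:prelim} introduces the kernel and the critical point. Section~\ref{sec:BVP} studies the boundary value problem (BVP) at that point, and Section~\ref{sec:sing} derives the asymptotics. The proof of Proposition~\ref{prop:cube}, which is independent of Sections~\ref{sec:BVP} and~\ref{sec:sing}, is postponed to Section~\ref{sec:walk}.

We write $f\lesssim g$ for $f=O(g)$, and $f\asymp g$ if also $g\lesssim f$. An estimate containing $\eps$ holds for every $\eps>0$, with a constant depending on $\eps$. We put $\HH=\{z:\Re z\geq0\}$ and, for small $z$,
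\[
\ell(z)=\log(1/|z|),\qquad \lambda(z)=\frac{\log\ell(z)}{\ell(z)}.
\]

\section{Analytic preliminaries and the critical point}\label{sec:prelim}

\subsection{A kernel functional equation}
For a series $G(x,y)$, let $\Delta_xG=(G-G(0,y))/x$ and $\Delta_yG=(G-G(x,0))/y$. Equation \eqref{eq:main} has the form $Q=t\mathcal T(Q)$, where $\mathcal T$ is a polynomial map of degree two with quadratic part
\[
\cN(G)=(1+x)y\,\Delta_xG\,\Delta_yG .
\]
With $u=t(1+x)/x$, define
\[
p=t(1+x)\frac{(1+y)^2}{y}+u(Q-B),\quad q=u(Q-A),\quad S=p+q+t(1+x)y,\quad K=1-S .
\]
We call $K$ the kernel. The series $p,q,S$ have non-negative coefficients, and their exponents in $x$ and $y$ are at least $-1$. The derivative $\cL_t=t\mathcal T'(Q)$ multiplies the monomial $x^iy^j$ by $p\mathbf 1_{j>0}+q\mathbf 1_{i>0}+t(1+x)y$. Equivalently,
\begin{equation}\label{eq:linear}
(1-\cL_t)G=KG+p\,G(x,0)+q\,G(0,y).
\end{equation}

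As in the quadratic method \cite{Brown}, we complete the square in \eqref{eq:main}. That equation reads $q^2-Mq+D=0$, where
\[
M=1-t(1+x)\Big(2+2y+\frac1y\Big)+u(B-A),\quad
D=u\big[t(1+x)^2(1+y)^2-(1-t(1+x)y)A\big].
\]
Since $K=M-2q$, we obtain
\begin{equation}\label{eq:square}
\Psi:=K^2=M^2-4D=:\Phi(t,x,y,A,B).
\end{equation}
Here $\Phi$ is a Laurent polynomial. Where $K=0$, its partial derivatives are $\Phi_A=4up$ and $\Phi_B=4uq$.

\subsection{Critical point}
For positive $t,x,y$ we regard $S$ as a function with values in $(0,\infty]$. It is lower semicontinuous, increasing in $t$, and strictly convex in $(\log x,\log y)$ where it is finite. The identity $A=t(1+x)(1+x+[y]Q)$ shows that $Q$ converges wherever $S$ does. Let $\Omega$ be the set of positive triples where $S<1$, and let $t_c$ be the supremum of $t$ on $\Omega$.

\begin{lem}\label{lem:crit}
The set $\Omega$ is open and non-empty, and $t_c<\infty$. We have $S(t_c,x,y)\geq1$, with equality at exactly one point $(x_c,y_c)$. The sets $\{(x,y):S(t,x,y)\leq1\}$ are compact and shrink to this point as $t\uparrow t_c$.
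\end{lem}

\begin{proof}
For $x_0,y_0>0$, the map $\mathcal T$ is analytic on the Banach algebra of series with norm $\sum|G_{ij}|x_0^iy_0^j$. For small $t$ the map $t\mathcal T$ is a contraction of the unit ball, so $\Omega\neq\emptyset$.

If $(t_0,x_0,y_0)\in\Omega$, then $\|\cL_{t_0}\|<1$. By the implicit function theorem, $Q$ is analytic in $t$ at $t_0$. By Pringsheim's theorem, $Q(t,x_0,y_0)$ then converges for some $t>t_0$. The degree bound gives $Q(t,cx,cy)\leq c^2Q(c^2t,x,y)$ for $c\geq1$. Hence $Q$ converges near $(t_0,x_0,y_0)$, and $\Omega$ is open.

The inequality $S\geq t(1+x)(2+2y+1/y)+t^2y/x$ shows that $t_c<\infty$. It also confines the sets $\{S\leq1\}$, for $t\geq t_c/2$, to a compact subset of $(0,\infty)^2$. Their limit points as $t\uparrow t_c$ satisfy $S(t_c,x,y)\leq1$. Openness of $\Omega$ gives $S(t_c,\cdot,\cdot)\geq1$, and strict convexity gives uniqueness.
\end{proof}

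We call $(x_c,y_c)$ the corner, and a subscript $c$ denotes a value at $(t_c,x_c,y_c)$. Thus $\Phi_{A,c}$ and $\Phi_{B,c}$ are positive. Let $\mathbb D=\{|x|<x_c,\,|y|<y_c\}$ and $\mathbb T=\{|x|=x_c,\,|y|=y_c\}$. Let $\cA$ be the algebra of series with finite norm $\|G\|=\sum|G_{ij}|x_c^iy_c^j$. For $|t|\leq t_c$, the series $Q(t)=Q(t,\cdot,\cdot)$ belongs to $\cA$ and depends continuously on $t$. The numbers
\[
s_{ij}(t)=x_c^iy_c^j\,[x^iy^j]S
\]
satisfy $|s_{ij}(t)|\leq s_{ij}(t_c)$. At $t=t_c$ they form the law of a random vector $(X,Y)$, which we call the step.

\begin{prop}\label{prop:cube}
At $t=t_c$, the numbers $A_{xxx}(x_c)$ and $B_{yyy}(y_c)$ are finite, and the step is centred. There exist $c_1,c_2>0$ such that, in the variables
\[
x=x_ce^{-\xi/c_1},\qquad y=y_ce^{-\eta/c_2},\qquad t=t_ce^{-\delta},\qquad \sigma=\xi+\eta,
\]
we have $\Psi(\xi,\eta,0)=\sigma^3+o(|\xi|^3+|\eta|^3)$ as $(\xi,\eta)\to0$ in $\HH^2$.
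\end{prop}

The proof is given in Section~\ref{sec:walk}. We pass freely between $(x,y,t)$ and $(\xi,\eta,\delta)$, and we put $\tilde X=X/c_1$, $\tilde Y=Y/c_2$.

\subsection{Zeros of the kernel}\label{sub:zeros}
The following facts are classical for steps bounded below by $-1$, see \cite{CB}. The series $S$ contains the monomials $t$, $t^2$, $tx$ and $ty$. Hence $|S|<1$ on $\{|t|\leq t_c\}\times\mathbb T$, except at $(t_c,x_c,y_c)$. For the same reason, at $t=t_c$ the function $\Re K$ is bounded below on $\mathbb T$ by a multiple of the squared distance to the corner.

Let $|t|\leq t_c$, $|x|=x_c$ and $(t,x)\neq(t_c,x_c)$. By Rouch\'e's theorem, $yK$ has exactly one zero in $|y|\leq y_c$. It is simple, lies in the open disc, and persists when $x$ moves slightly inwards. It tends to $y_c$ as $(t,x)\to(t_c,x_c)$. Indeed, at $(t_c,x_c)$ and with $z=y/y_c$,
\[
zK=(z-1)\Big(1-\sum_{k\geq0}\PP(Y\geq k)z^k\Big),\qquad \sum_{k\geq0}\PP(Y\geq k)=1,
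\]
so that $z=1$ is the only zero in the closed unit disc. The same holds with $x$ and $y$ exchanged.

\section{The boundary value problem at the critical point}\label{sec:BVP}

In this section $t=t_c$, $\cL=\cL_{t_c}$ and $r=|\xi|+|\eta|$. The function $\psi=-K=\E e^{-\xi\tilde X-\eta\tilde Y}-1$ is of class $C^1$ on $\HH^2$, as are $p$ and $q$. The function $\Psi$ is of class $C^3$.

\subsection{An approximate invariant}
Define non-negative coefficients by
\[
\tfrac13\Phi_{A,c}\,A=\sum a_{n,k}e^{-n\xi-k\delta},\qquad
\tfrac13\Phi_{B,c}\,B=\sum b_{n,k}e^{-n\eta-k\delta},
\]
where $k\in\mathbb N$, and $n\in\mathbb N/c_1$ or $n\in\mathbb N/c_2$ respectively. Set
\begin{gather*}
\chi(z)=\frac12-\frac1z+\frac{1-e^{-z}}{z^2}=\int_0^1(1-s)(1-e^{-sz})\,ds,\\
m_1(\xi)=\sum a_{n,k}n^3\chi(n\xi),\qquad m_2(\eta)=\sum b_{n,k}n^3\chi(n\eta).
\end{gather*}
The functions $m_i$ are continuous on $\HH$ and vanish at $0$. The function $\Phi_{A,c}A_\xi-3\xi^2m_1(\xi)$ is a quadratic polynomial. In the identity $\Psi_\xi=\Phi_AA_\xi+\Phi_\xi$, the coefficients $\Phi_A$ and $\Phi_\xi$ are $C^3$ functions of $(\xi,\eta)$. Proposition~\ref{prop:cube} therefore gives
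\begin{equation}\label{eq:grad}
\Psi_\xi=3\sigma^2+3\xi^2m_1(\xi)+O(r^3),\qquad \Psi_\eta=3\sigma^2+3\eta^2m_2(\eta)+O(r^3).
\end{equation}
Both derivatives vanish at a zero of $K$. At such a point the variables separate:
\begin{equation}\label{eq:inv}
\xi^2m_1(\xi)=\eta^2m_2(\eta)+O(r^3)=-\sigma^2+O(r^3).
\end{equation}

\begin{lem}\label{lem:slow}
For $i=1,2$ and $\xi\to0$ in $\HH$, we have $m_i(\xi)\sim m_1(|\xi|)$ and $\xi m_i'(\xi)=o(m_i(\xi))$. In particular $|m_i(\xi)|=|\xi|^{o(1)}$.
\end{lem}

\begin{proof}
The integral formula shows that $\Re\chi>0$ on $\HH\setminus\{0\}$. It also shows that $\Im\chi(z)\geq0$ when $\Im z\geq0$, because $(1-s)e^{-s\Re z}$ decreases in $s$. Moreover $|z\chi'|+|z^2\chi''|\lesssim|\chi|\asymp\min(1,|z|)$ on $\HH$. The terms of $m_i(\xi)$ thus lie in one quadrant, and
\begin{equation}\label{eq:m}
|\xi m_i'(\xi)|+|\xi^2m_i''(\xi)|\lesssim|m_i(\xi)|\asymp m_i(|\xi|)\asymp m_i(2|\xi|).
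\end{equation}
At a real point $\xi=\eta=\rho>0$, the identity $\Psi=\psi^2$ and Cauchy's estimate applied to \eqref{eq:grad} give
\begin{equation}\label{eq:transverse}
2\psi\,\E\big[(\tilde X-\tilde Y)^2e^{-\rho(\tilde X+\tilde Y)}\big]\leq(\partial_\xi-\partial_\eta)^2\Psi\lesssim\rho\,(m_1(\rho)+m_2(\rho)+\rho).
\end{equation}
Since $\psi\sim(2\rho)^{3/2}$ and $\PP(\tilde X\neq\tilde Y)>0$, we get $m_1(\rho)+m_2(\rho)\gtrsim\rho^{1/2}$.

For small imaginary $\xi$, Section~\ref{sub:zeros} provides a small zero $\eta\in\HH$ of $K$. By \eqref{eq:inv} we have $\sigma=o(r)$, so $\eta\sim-\xi$. Then \eqref{eq:inv} and \eqref{eq:m} give $m_1(\rho)\asymp m_2(\rho)\gtrsim\rho^{1/2}$, and $m_1(\xi)\sim m_2(-\xi)$ on the imaginary axis.

Consider $m_1(\rho z)/m_1(\rho)$ for $\Re z\geq0$ and $m_2(-\rho z)/m_1(\rho)$ for $\Re z\leq0$. By \eqref{eq:m}, these families are precompact for $C^1$ convergence on compact sets avoiding $0$. Any pair of limits as $\rho\to0$ agrees on the imaginary axis. It therefore forms a holomorphic function on $\mathbb C\setminus\{0\}$ with non-negative real part. By Liouville's theorem this function is constant, and its value at $z=1$ is $1$.
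\end{proof}

Put $h(\rho)=\rho\sqrt{m_1(\rho)}$.

\begin{lem}\label{lem:neck}
Let $\xi\neq0$ be small, with $0\leq\Re\xi\leq\frac9{10}h$, where $h=h(|\xi|)$. Then $K(\xi,\cdot)$ has a unique zero $\eta(\xi)$ with $|\sigma-h|<h/20$. It is simple, and it satisfies $\sigma\sim h$. The same holds with $\xi$ and $\eta$ exchanged.
\end{lem}

\begin{proof}
The zero attached to $i\Im\xi$ in Section~\ref{sub:zeros} has $\Re\sigma\geq0$, and $\sigma^2\sim h^2$ by \eqref{eq:inv}. So it has $\sigma\sim h$. Within distance $O(h)$ of this zero in $\HH^2$, both derivatives in \eqref{eq:grad} equal $3(\sigma^2-h^2)+o(h^2)$. Integrating along a segment, we find
\[
\Psi=(\sigma-h)^2(\sigma+2h)+o(h^3).
\]
Fix $c\in(0,1/20]$. By Rouch\'e's theorem, $K^2$ has exactly two zeros with $|\sigma-h|<ch$ when $\xi$ is small enough. Hence $K$ has exactly one.
\end{proof}

\subsection{Conformal gluing function}
We shall use Cauchy's formula in the following form. Let $\Gamma$ be a Lipschitz graph over the imaginary axis, passing through $0$, oriented upwards, and cutting a small disc in two. Let $f_+$ and $f_-$ be holomorphic on the right and left parts. Assume that they are continuous up to the boundary except at $0$, where they are $O(|w|^{-\kappa})$ with $\kappa<1$. Then
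\begin{equation}\label{eq:cauchy}
f_\pm(w)=E(w)+\frac1{2\pi i}\int_\Gamma\frac{f_+(z)-f_-(z)}{w-z}\,dz,
\end{equation}
where $E$ is the Cauchy integral over the boundary circle. Suppose that the jump $f_+-f_-$ is $O(|z|^s)$, with $s>-1$ not an integer. Expanding $1/(w-z)$ in powers of $w$ shows that
\begin{equation}\label{eq:cauchy2}
f_\pm(w)=P(w)+O(|w|^{s-\eps})\quad\text{if }\operatorname{dist}(w,\Gamma)\geq|w|^2,
\end{equation}
where $P$ is the same polynomial for both signs, has degree less than $s$, and is zero if $s<0$.

Near $0$, define $\mathcal G_\pm=\{w\neq0:\pm\Re w>-|w|/\ell(w)\}$ and $\cO=\mathcal G_+\cap\mathcal G_-$.

\begin{prop}\label{prop:glue}
We have $m_i(\xi)\sim\pi^2/\ell(\xi)^2$. There is a real constant $c_0$ such that the function
\[
Z(w)=\frac w\pi\Big(\log\frac1w+c_0\Big)
\]
satisfies $\eta(Z(w))=Z(-w)+O(|w|^{2-\eps})$ for $w\in\cO$.
\end{prop}

\begin{proof}
Let $w_i(\xi)=\xi\sqrt{m_i(\xi)}$. By Lemma~\ref{lem:slow}, the derivative of $\log w_i$ with respect to $\log\xi$ tends to $1$, and $\arg w_i'\to0$. So $w_i$ is univalent on a small half-disc, and near $0$ its image is the region to the right of a nearly vertical graph.

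Let $\Gamma$ be the image under $w_1$ of the curve $\Re\xi=h(|\Im\xi|)/10$. It is also a nearly vertical Lipschitz graph. For $\xi$ as in Lemma~\ref{lem:neck} and $w=w_1(\xi)$, taking square roots in \eqref{eq:inv} gives
\begin{equation}\label{eq:roots}
w_2(\eta(\xi))=-w+O(|w|^{2-\eps}),\qquad \sigma=\mp iw+O(|w|^{2-\eps})\quad(\pm\Im w>0).
\end{equation}
If $w\in\Gamma$, the disc of radius $h/2$ around $\eta(\xi)$ lies in $\HH$, and its image under $w_2$ contains a disc of radius $|w|^{1+o(1)}$ around $w_2(\eta(\xi))$. Hence $w_2^{-1}(-w)$ is defined on $\Gamma$ and to its left, and on $\Gamma$ it equals $\eta(\xi)+O(|w|^{2-\eps})$.

Since $\log w-\log(-w)=\pm i\pi$, the functions
\[
f_+(w)=w_1^{-1}(w)+\frac w\pi\log w,\qquad f_-(w)=-w_2^{-1}(-w)+\frac w\pi\log(-w)
\]
have jump $O(|w|^{2-\eps})$ across $\Gamma$. They vanish at $0$ and are real on the real axis. By \eqref{eq:cauchy2}, there is a real $c_0$ such that
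\begin{equation}\label{eq:inverse}
w_1^{-1}(w)=Z(w)+O(|w|^{2-\eps}),\qquad w_2^{-1}(-w)=Z(-w)+O(|w|^{2-\eps})
\end{equation}
on the respective sides of $\Gamma$, at distance at least $|w|^2$ from it. Taking $w$ real and using Lemma~\ref{lem:slow} proves the first claim.

For $w\in\cO$ we now have $h(|Z(w)|)\sim|w|$ and
\begin{equation}\label{eq:ReZ}
\Re Z(w)=\frac{|w|}2+\frac{\ell(w)\Re w}{\pi}+o(|w|)\in\Big[\frac{|w|}6,\frac{5|w|}6\Big].
\end{equation}
So Lemma~\ref{lem:neck} applies to $\xi=Z(w)$, and \eqref{eq:inverse} applies at the point $w_1(\xi)$. It yields $w_1(\xi)=w+O(|w|^{2-\eps})$. The second claim follows from \eqref{eq:roots}, because $Z(w)+Z(-w)=\mp iw$.
\end{proof}

\subsection{Invariant lemma}
Let $f_1(\xi)$ and $f_2(\eta)$ be holomorphic near $0$ in the interior of $\HH$. We associate with them the functions
\[
f_+(w)=f_1(Z(w))\ \text{ on }\mathcal G_+,\qquad f_-(w)=-f_2(Z(-w))\ \text{ on }\mathcal G_-,
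\]
and we apply \eqref{eq:cauchy} with $\Gamma=[-iv_0,iv_0]$, where $v_0>0$ is small and fixed. Two remarks extend the resulting estimates.
\begin{enumerate}
\item[(R1)] If the bound on the jump holds throughout $\cO$, the path can be pushed inside $\cO$ to a distance $\gtrsim|w|/\ell(w)$ from $w$. The estimates then hold up to the imaginary axis. Adding the jump extends them to all of $\mathcal G_\pm$.
\item[(R2)] By \eqref{eq:ReZ}, the set $Z(\mathcal G_+)$ contains all small $\xi\neq0$ with $\Re\xi\geq h/4$. If $0<\Re\xi<h/4$, then $\eta(\xi)\in Z(\mathcal G_+)$. A relation between $f_1$ and $f_2$ on the zeros of $K$ thus transfers the estimates to these $\xi$, and symmetrically for $\eta$.
\end{enumerate}

\begin{lem}[Invariant lemma]\label{lem:invariant}
Assume that $f_i(\xi)=O(|\xi|^{-\kappa})$ for some $\kappa\in(0,1)$, and that at the zeros of $K$ near $0$,
\[
f_1(\xi)+f_2(\eta)=O\big(r\,(|f_1(\xi)|+|f_2(\eta)|+r)\big).
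\]
Then $f_1=e_0+O(|\xi|^{1-\eps})$ and $f_2=-e_0+O(|\eta|^{1-\eps})$ for some constant $e_0$. If $e_0=0$, there is a constant $e_1$ such that $f_i(Z(w))=e_1w+O(w^{2-\eps})$ as $w\downarrow0$, for $i=1,2$.
\end{lem}

\begin{proof}
Suppose that $f_i=O(|\xi|^s)$ with $-1<s<1$. For $w\in\cO$, Proposition~\ref{prop:glue} and Cauchy's estimate on a disc of radius $|w|/10$ give $f_2(\eta(Z(w)))-f_2(Z(-w))=O(|w|^{s+1-\eps})$. The jump is therefore $O(|w|^{s+1-\eps})$ on $\cO$. We now apply \eqref{eq:cauchy2}, (R1) and (R2) three times. With $s=-\kappa$ we find that the $f_i$ are bounded. With $s=0$ we obtain the first claim. If $e_0=0$, the value $s=1-\eps$ gives the second.
\end{proof}

Let $G$ be holomorphic in $\mathbb D$, and put $F=(1-\cL)G$, $g_1=G(x,0)$, $g_2=G(0,y)$. Substituting $G=g_1+y\Delta_yG$ or $G=g_2+x\Delta_xG$ in \eqref{eq:linear} gives the BVP
\begin{equation}\label{eq:BVP}
\begin{cases}
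(K+p)\,g_1+q\,g_2=F&\text{where } yK=0,\ x\neq0,\\
p\,g_1+(K+q)\,g_2=F&\text{where } xK=0,\ y\neq0.
\end{cases}
\end{equation}
The coefficient $K+p=1-q-t(1+x)y$ has modulus at least $p_c$ when $|x|=x_c$ and $|y|\leq y_c$. By Section~\ref{sub:zeros}, the first line therefore expresses $g_1$, near any point other than $x_c$ of the circle $|x|=x_c$, through $F$ and interior values of $g_2$. The second line does the same for $g_2$.

\begin{lem}\label{lem:unique}
Let $g_1,g_2$ be holomorphic in $|x|<x_c$ and $|y|<y_c$, and satisfy \eqref{eq:BVP} with $F=0$. If $g_1=O(|\xi|^{-\kappa})$ and $g_2=O(|\eta|^{-\kappa})$ near the corner, with $\kappa<1$, then $g_1=g_2=0$.
\end{lem}

\begin{proof}
By the preceding remark, and by Lemma~\ref{lem:invariant} applied to $p_cg_1$ and $q_cg_2$, both functions are continuous on the closed discs, and $pg_1+qg_2=O(r^{1-\eps})$ near the corner. Since $|K|\gtrsim r^2$ on $\mathbb T$, the function $G=-(pg_1+qg_2)/K$ is integrable on $\mathbb T$. For fixed $x\neq x_c$ of modulus $x_c$, the formula
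\[
G=g_1-y\,\frac{(K+p)g_1+qg_2}{yK}
\]
extends $G$ holomorphically to $|y|<y_c$, with value $g_1(x)$ at $y=0$. The symmetric statement holds too. So the Fourier coefficients $G_z$, $z\in\mathbb Z^2$, vanish outside $\mathbb N^2$, and $G=\cL G$. Consequently $|G_z|\leq\E|G_{z-(X,Y)}|$.

As $G_z\to0$ at infinity, $|G_z|$ attains its maximum. If it does so at $z$, it also does so at $z-(0,1)$, and eventually outside $\mathbb N^2$. Hence $G=0$.
\end{proof}

\subsection{Solution of the linearized equation}
For $F\in\cA$ put $G=\sum_{n\geq0}\cL^nF$. To check convergence, we may assume that $F$ has non-negative coefficients. The partial sums satisfy
\[
KG_N+pG_N(x,0)+qG_N(0,y)=F-\cL^NF,\qquad\|\cL^NF\|\leq\|F\|.
\]
Evaluation at the corner gives $p_c\|g_1\|+q_c\|g_2\|\leq\|F\|$. At the positive points of $\mathbb D$ we have $K\neq0$, so $G$ converges in $\mathbb D$. It follows that $\cL^NF\to0$ in $\mathbb D$, and that \eqref{eq:BVP} holds. Moreover $\Lambda(F)=G(0,0)$ is a bounded linear functional on $\cA$, and
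\begin{equation}\label{eq:Lambda}
\Lambda((1-\cL)U)=U(0,0)\qquad(U\in\cA).
\end{equation}

For $w\in\cO$, let $F[w]$ be the value of $F$ at the zero $(Z(w),\eta(Z(w)))$ of the kernel. Define
\[
J(F)=\int_{-v_0}^{v_0}F[iv]\,dv,\qquad d=\min(x_c-|x|,\,y_c-|y|),\qquad \|F\|_*=\sup_{\mathbb D}\,d^{4/3}|F|.
\]
At the zero indexed by $w$ we have $d\asymp|w|$.

\begin{prop}\label{prop:linear}
There is a constant $\kappa_0>0$ such that $\Lambda(F)=\kappa_0J(F)+O(\|F\|_*)$ for all $F\in\cA$. Moreover, for small real $\xi=\eta=\rho>0$,
\begin{equation}\label{eq:trace}
|g_1|+|g_2|\lesssim\Big(\|F\|_*+\int_{-v_0}^{v_0}|F[iv]|\,dv\Big)\frac{\ell(\rho)}\rho .
\end{equation}
\end{prop}

\begin{proof}
Let $N=\sup(x_c-|x|)^{3/2}|g_1|+\sup(y_c-|y|)^{3/2}|g_2|$, which is finite. Take $f_1=p_cg_1$ and $f_2=q_cg_2$. As in Lemma~\ref{lem:invariant}, the jump on $\cO$ is $F[w]+O(N|w|^{-1/2-\eps})$. Also $E=O(N)$ near $0$. In the part of \eqref{eq:cauchy} that involves $F$, write $\frac1{w-z}=\frac1w+\frac z{w(w-z)}$. With (R1), this gives on $\mathcal G_\pm$
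\begin{equation}\label{eq:pole}
f_\pm(w)=\frac{J(F)}{2\pi w}+O\big(\|F\|_*|w|^{-4/3-\eps}+N|w|^{-1/2-\eps}\big).
\end{equation}
Using (R2) near the corner and \eqref{eq:BVP} near the rest of the circle, we deduce
\begin{equation}\label{eq:gain}
|g_1(x)|\lesssim(N+\|F\|_*+|J(F)|)\,(x_c-|x|)^{-7/5},
\end{equation}
and similarly for $g_2$.

We claim that $N\lesssim\|F\|_*+|J(F)|$. Otherwise there is a sequence with $N=1$ and $\|F\|_*+|J(F)|\to0$. By \eqref{eq:gain}, the larger supremum in $N$ is attained in a fixed compact set. So a subsequence of the pairs $(g_1,g_2)$ converges to a non-zero solution of \eqref{eq:BVP} with $F=0$. By \eqref{eq:pole} and (R2), this limit satisfies the growth condition of Lemma~\ref{lem:unique}, a contradiction. The claim and \eqref{eq:cauchy}, for real $w$, prove \eqref{eq:trace}.

Now let $F_n=n(x/x_c)^{\lfloor c_1n\rfloor}(y/y_c)^{\lfloor c_2n\rfloor}$. Then $\|F_n\|_*\to0$. Since $F_n=ne^{-n\sigma+O(r)}$, and $\sigma\sim|v|$ at the zero indexed by $iv$, we have $J(F_n)\to2$. By the claim, the non-negative numbers $\Lambda(F_n)$ are bounded. Pass to a subsequence along which they tend to a limit $2\kappa_0$. Applying the claim to $F-J(F)F_n/J(F_n)$ and letting $n\to\infty$ gives $\Lambda(F)=\kappa_0J(F)+O(\|F\|_*)$.

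Suppose that $\kappa_0=0$. For the source $F_n$ we have $G\geq\cL G\geq0$ coefficientwise. This implies $G_{i,j-1}\geq t_cG_{ij}$ for $j\geq1$, and $G_{i-1,j+1}\geq t_c^2G_{ij}$ for $i\geq1$. So every coefficient of $G$ tends to $0$ together with $G_{00}$. As $N$ stays bounded, $f_+\to0$ pointwise. Then \eqref{eq:pole} yields $1/w=O(w^{-1/2-\eps})$ as $w\downarrow0$, which is false.
\end{proof}

\subsection{Derivatives in the length variable}
A dot denotes the derivative $t\partial_t=-\partial_\delta$, evaluated at $t_c$.

\begin{lem}\label{lem:moments}
We have $\sum a_{n,k}(1+n)k<\infty$. There is $\gamma>0$ such that, as $\rho\downarrow0$,
\begin{equation}\label{eq:tails}
\sum_{n>1/\rho}a_{n,k}\,nk=\frac{\pi\gamma}{\ell(\rho)}\big(1+O(\lambda(\rho))\big),\qquad
\sum_{n\leq1/\rho}a_{n,k}\,k^2\lesssim\frac{\ell(\rho)}\rho .
\end{equation}
The same holds for $b_{n,k}$, with the same $\gamma$. Furthermore $\Psi_{\xi\delta}=\Psi_{\eta\delta}=0$ at the origin, and at $\xi=\eta=\rho$,
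\begin{equation}\label{eq:Qdot}
\dot Q\lesssim\rho^{-1/2}/\ell(\rho),\qquad \ddot Q\lesssim\rho^{-5/2}\ell(\rho).
\end{equation}
\end{lem}

\begin{proof}
Write $\ell=\ell(\rho)$ and $\lambda=\lambda(\rho)$. Differentiating $Q=t\mathcal T(Q)$ gives the following identities between series with non-negative terms:
\[
\dot Q=\sum_{n\geq0}\cL^nQ,\qquad \ddot Q=\sum_{n\geq0}\cL^n\big(2\dot Q-Q+2t_c\cN(\dot Q)\big).
\]
Hence $\dot A,\dot B\in\cA$, and $\dot Q$ converges in $\mathbb D$. So $\Psi_\delta=\Phi_AA_\delta+\Phi_BB_\delta+\Phi_\delta$ is continuous on $\HH^2$. It vanishes at the interior zeros of $K$, and therefore at the origin.

Let $f_1(\xi)=\Psi_\delta(\xi,0)$ and $f_2(\eta)=\Psi_\delta(0,\eta)$. The coefficients $\Phi_A,\Phi_B,\Phi_\delta$ are of class $C^3$, so for some constant $c$,
\begin{gather}
f_1(\xi)=(3+O(\xi))\sum a_{n,k}\,k(1-e^{-n\xi})+c\,\xi+O(\xi^2),\label{eq:f1}\\
\Psi_\delta=f_1(\xi)+f_2(\eta)+O\big(r(|f_1|+|f_2|+r)\big).\notag
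\end{gather}
Lemma~\ref{lem:invariant} applies with $e_0=0$, and gives $f_i(\rho)=e_1\pi\rho\,\ell^{-1}(1+O(\lambda))+O(\rho^{2-\eps})$. On the other hand $\Psi_\delta(\rho,\rho)=-2\psi\dot S$, where $\psi\asymp\rho^{3/2}$ and $\dot S\geq S\geq1$. Thus $e_1<0$, and we set $\gamma=-e_1/3$. We also obtain $\dot S\lesssim\rho^{-1/2}/\ell$. Since $\dot S\geq u(\dot Q-\dot A)$, the bound on $\dot Q$ follows.

We have $f_i(\rho)=o(\rho)$. By \eqref{eq:f1}, this shows that $\sum a_{n,k}nk<\infty$, that the two mixed derivatives vanish, and that
\[
\sum a_{n,k}\,nk\,\chi_1(n\rho)=\frac{\pi\gamma}\ell(1+O(\lambda)),\qquad \chi_1(z)=1-\frac{1-e^{-z}}z .
\]
For $z>0$ we have $\max(0,1-1/z)\leq\chi_1(z)\leq\min(1,z)$. Up to an error $O(\ell^{-2})$, the last sum therefore lies between the tails of $\sum a_{n,k}nk$ over $n>\ell^2/\rho$ and over $n>\ell^{-2}/\rho$. Multiplying $\rho$ by a fixed power of $\ell$ changes $\ell$ by a factor $1+O(\lambda)$. This proves the first estimate in \eqref{eq:tails}.

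The source $2\dot Q-Q+2t_c\cN(\dot Q)$ has non-negative coefficients. By the bound on $\dot Q$, it is $O(d^{-1}\ell(d)^{-2})$ for small $d$, and so are its polynomial truncations. Since $\int_0 v^{-1}\ell(v)^{-2}dv$ converges, \eqref{eq:trace} and monotone convergence give $\ddot A+\ddot B\lesssim\ell/\rho$. This proves the second estimate in \eqref{eq:tails}. Finally, \eqref{eq:linear} gives $\psi\ddot Q\leq p\ddot A+q\ddot B$ at $(\rho,\rho)$, which is the bound on $\ddot Q$.
\end{proof}

\section{Singularity analysis}\label{sec:sing}

\subsection{Statement of the result}
A $\Delta$-domain at $t_c$ is a set $\{|t|<t_1,\ t\neq t_c,\ |\arg(t_c-t)|<\varphi\}$, with $t_1>t_c$ and $\varphi>\pi/2$.

\begin{prop}\label{prop:sing}
The series $W$ extends analytically to a $\Delta$-domain at $t_c$. As $t\to t_c$ in this domain,
\[
(t\partial_t)^3W(t)\sim\frac{C}{\delta\log^2(1/\delta)},\qquad C=\frac{3\pi^2\kappa_0\gamma^2x_c}{2t_c(1+x_c)}.
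\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
We use the transfer theorem \cite[Theorems VI.2 and VI.3]{FS}: if $f$ is analytic in a $\Delta$-domain at $1$ and $f(z)\sim(1-z)^{-a}\log^{-2}\frac1{1-z}$ there, with $a>0$, then $[z^n]f\sim n^{a-1}/(\Gamma(a)\log^2n)$. With $a=1$ it gives Theorem~\ref{thm:main}, and shows that $\mu=1/t_c$.

A D-finite series with integer coefficients and positive radius of convergence is annihilated by a Fuchsian operator with rational exponents. This is a theorem of Andr\'e, Chudnovsky and Katz, see \cite{BRS} and the references there. If $W$ were D-finite, $(t\partial_t)^3W$ would thus be equivalent to $c\,\delta^a\log^k(1/\delta)$ as $\delta\downarrow0$, with $a\in\mathbb Q$ and $k\in\mathbb N$. This contradicts Proposition~\ref{prop:sing}.

Finally, let $V_n=n^5W_nt_c^n$. By Cauchy's estimates, Proposition~\ref{prop:sing} can be differentiated twice in a smaller $\Delta$-domain. This gives $\sum V_nz^n\sim2C(1-z)^{-3}\log^{-2}\frac1{1-z}$. Apply the transfer theorem to this series multiplied by $1-z$ and by $(1-z)^2$. The first and second differences of $V_n$ are found to be equivalent to $2V_n/n$ and $2V_n/n^2$. Hence $V_{n-1}V_{n+1}/V_n^2=1-(2+o(1))/n^2$, and $W_{n-1}W_{n+1}/W_n^2=1+(3+o(1))/n^2$.
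\end{proof}

\subsection{The kernel near the critical point}
From now on $r=|\xi|+|\eta|+|\delta|^{1/2}$. In the next lemma, $(\xi,\eta,\delta)$ tends to $0$ in $\HH^3$.

\begin{lem}\label{lem:near}
\textup{(i)} For every fixed $\omega\geq1$, with $\ell=\ell(r)$ and $\lambda=\lambda(r)$,
\[
\Psi_\eta(\xi,\eta,\delta)-\Psi_\eta(\xi,\eta,0)=-\frac{3\pi\gamma\delta}\ell+O\Big(\frac{\lambda|\delta|}\ell+\frac{r^2}{\ell^\omega}\Big).
\]
The same holds for $\Psi_\xi$.

\textup{(ii)} For small real $\theta$ with $(\theta,\delta)\neq0$, put $r_0=|\theta|+|\delta|^{1/2}$ and
\[
h=h(\theta,\delta)=\Big(\frac{\pi^2\theta^2}{\ell(r_0)^2}+\frac{\pi\gamma\delta}{\ell(r_0)}\Big)^{1/2},\qquad|\arg h|\leq\frac\pi4,\qquad R=|\sigma|+|h|.
\]
If $\xi=i\theta+O(h)$, then $\Psi_\eta=3(\sigma^2-h^2)+o(R^2)$ and $\Psi=(\sigma-h)^2(\sigma+2h)+o(R^3)$.
\end{lem}

\begin{proof}
(i) The quantity $T_{n,k}=e^{-n\eta}(1-e^{-k\delta})-k\delta$ satisfies
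\[
|T_{n,k}|\lesssim nkr^3+k^2r^4,\qquad |T_{n,k}|\leq2k|\delta|,\qquad |T_{n,k}+k\delta|\leq2 .
\]
Use the first bound for $n\leq1/r$ and the second for $n>1/r$. Lemma~\ref{lem:moments} gives $\sum b_{n,k}|T_{n,k}|\lesssim\ell r^3$. Thus $B(\eta,\delta)-B(\eta,0)=\delta B_\delta(0,0)+O(\ell r^3)$, and likewise for $A$. We also have
\[
B_\eta(\eta,\delta)-B_\eta(\eta,0)=\delta B_{\eta\delta}(0,0)+\frac{3\Sigma}{\Phi_{B,c}},\qquad\Sigma=\sum b_{n,k}\,n\,T_{n,k}=O(\delta).
\]
By \eqref{eq:square}, $\Psi_\eta$ is a smooth function of $\xi,\eta,\delta,A,B,B_\eta$. So the difference in (i) equals $\delta\,\Psi_{\eta\delta}(0)+3\Sigma+O(\ell r^3)$, and $\Psi_{\eta\delta}(0)=0$.

Split $\Sigma$ at $n=\ell^{-\omega}/r$ and $n=\ell^\omega/r$, and use the three bounds on $T_{n,k}$ in the three ranges, together with \eqref{eq:tails}. The first range contributes $O(r^2\ell^{-\omega})$ and the second $O(\lambda|\delta|/\ell)$. The third contributes $-\pi\gamma\delta\ell^{-1}(1+O(\lambda))+O(r^2\ell^{-2\omega})$, because $\sum b_{n,k}n^3<\infty$.

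(ii) We first show that $\Psi_\xi$ and $\Psi_\eta$ both equal $3(\sigma^2-h^2)+o(R^2)$. If $|\sigma|\geq r_0$, then $r\lesssim|\sigma|$ and $h=o(\sigma)$, and this is clear from (i) and \eqref{eq:grad}. Otherwise $r\asymp r_0$ and $|h|^2\asymp r^2/\ell^2+|\delta|/\ell$. The assertion then follows from (i), \eqref{eq:grad} and Proposition~\ref{prop:glue}, since $\xi^2$ and $\eta^2$ are both $-\theta^2+O(rR)$. In particular, the zero of $K(i\theta,\cdot,\delta)$ given by Section~\ref{sub:zeros}, which has $\Re\sigma\geq0$, satisfies $\sigma\sim h$. Integration along a segment starting from this zero gives the formula for $\Psi$.
\end{proof}

\subsection{Continuation of the generating function}
Set
\[
U=Q(t_c)-Q(t),\qquad L=\tfrac12\log(1/|\delta|),\qquad\tau=(|\delta|/L)^{1/2}.
\]

\begin{lem}\label{lem:Delta}
The $\cA$-valued function $Q(t)$ extends analytically to a $\Delta$-domain at $t_c$. There is $\varphi_0\in(\pi/2,\pi)$ such that $\|U\|\lesssim\tau^{3/2}$ for small $\delta$ with $|\arg\delta|<\varphi_0$.
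\end{lem}

\begin{proof}
The action of $\cL_t$ on monomials shows that, for $|t|\leq t_c$,
\begin{equation}\label{eq:normL}
\|\cL_t\|\leq\max\Big(\sum|s_{ij}(t)|,\ 1-p_c,\ 1-q_c\Big).
\end{equation}
If $t\neq t_c$, then $|s_{00}(t)|<s_{00}(t_c)$, so $\|\cL_t\|<1$. The implicit function theorem continues $Q$ around every such $t$. It remains to make this quantitative for small $\delta\in\HH\setminus\{0\}$.

\emph{Step 1: $\|U\|\lesssim\tau^{3/2}$ for $\delta\in\HH$.} Since $|1-e^{-k\delta}|\lesssim1-e^{-k|\delta|}$, we may assume $\delta>0$. Then $\|U\|$ is the value of $U$ at the corner. There $K(t)=S(t_c)-S(t)\gtrsim U-U(x_c,0)$. We have $U(x_c,0)=O(\delta)$ by Lemma~\ref{lem:moments}, and $K(t)\asymp\tau^{3/2}$ by Lemma~\ref{lem:near}(ii).

\emph{Step 2: $1-\|\cL_t\|\gtrsim\tau^{3/2}$ for $\delta\in\HH$.} On $\mathbb T$ we have $\xi=i\theta$, and $\sigma$ is imaginary. Near the corner, Lemma~\ref{lem:near}(ii) gives $|\Psi|\asymp R^3$ and $\Psi_\eta=O(R^2)$. By Proposition~\ref{prop:cube}, $\Psi_{\eta\eta\eta}$ is bounded uniformly in $t$. Taylor's formula on an interval of length $R$ then gives $\Psi_{\eta\eta}=O(R)$. Hence $K_{\eta\eta\eta}=O(R^{-3/2})$. On the rest of $\mathbb T$, the kernel stays away from $0$, so $K_{\eta\eta\eta}$ is bounded. As $|h|^2\gtrsim\tau^2+\theta^2/L^2$, Parseval's identity yields
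\begin{equation}\label{eq:parseval}
\sum j^6|s_{ij}(t)|^2\lesssim1+\iint\frac{d\theta\,d(\Im\sigma)}{R^3}\lesssim1+\int\frac{d\theta}{\tau^2+\theta^2/L^2}\lesssim\frac L\tau .
\end{equation}

We compare this with the law of the step. The variable $\tilde X+\tilde Y$ is centred and bounded below, and $\E e^{-\rho(\tilde X+\tilde Y)}-1\sim(2\rho)^{3/2}$. By the Tauberian theorem of Bingham and Doney \cite[Theorem 8.1.6]{BGT}, this implies $\PP(\tilde X+\tilde Y>n)\sim cn^{-3/2}$ with $c>0$. By \eqref{eq:transverse} with $\rho=1/n$,
\[
\E\big[(\tilde X-\tilde Y)^2;\ \tilde X+\tilde Y\leq2n\big]\lesssim n^{1/2}/\log^2n .
\]
By Markov's inequality, for a large constant $C_1$ the set of steps
\[
\mathcal B_n=\{n<\tilde X+\tilde Y\leq2n,\ |\tilde X-\tilde Y|\leq C_1n/\log n\}
\]
therefore has probability $\gtrsim n^{-3/2}$. It contains $O(n^2/\log n)$ lattice points $(i,j)$, all with $j\asymp n$.

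Take $n=C_2/\tau$ with $C_2$ fixed, so that $\log n\sim L$. By \eqref{eq:parseval} and the Cauchy--Schwarz inequality,
\[
\sum_{\mathcal B_n}|s_{ij}(t)|\lesssim n^{-3}(n^2/L)^{1/2}(L/\tau)^{1/2}=C_2^{-1/2}n^{-3/2}.
\]
If $C_2$ is large, this is at most half of $\sum_{\mathcal B_n}s_{ij}(t_c)$. Since $|s_{ij}(t)|\leq s_{ij}(t_c)$ for all $i,j$, Step 2 follows from \eqref{eq:normL}.

\emph{Step 3: continuation.} Let $t_0=t_ce^{-\delta_0}$ with $\delta_0\in\HH$, and put $s=1-t_0/t$. For $Q(t)=Q(t_0)+V$, equation \eqref{eq:main} becomes
\begin{equation}\label{eq:fixed}
(1-\cL_{t_0})V=sQ(t_0)+sV+t_0\cN(V).
\end{equation}
Assume $\delta_0\neq0$, and evaluate $\tau$ at $\delta_0$. By Step 2, $\mathcal R=(1-\cL_{t_0})^{-1}$ has norm $O(\tau^{-3/2})$. Note that $\delta_0=o(\tau^{3/2})$. Taking $t=t_c$ in \eqref{eq:fixed} and using Step 1, we find $|\delta_0|\,\|\mathcal RQ(t_0)\|\lesssim\tau^{3/2}$.

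It follows that $V\mapsto\mathcal R(sQ(t_0)+sV+t_0\cN(V))$ is a contraction of the ball $\|V\|\leq c'\tau^{3/2}$ whenever $|s|\leq c|\delta_0|$, for suitable constants $c,c'>0$. Its fixed point is analytic in $t$. By continuity, it equals $Q(t)-Q(t_0)$ for $t$ near $t_0$ with $|t|\leq t_c$. We have thus continued $Q$ to discs of radius $\asymp|\delta_0|$ around the points $\delta_0\in\HH$. These continuations agree because $\HH$ is convex, and the discs cover a sector of opening greater than $\pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sing}}
Apply $\Lambda$ to \eqref{eq:fixed} with $t_0=t_c$ and $V=-U$. By \eqref{eq:Lambda},
\[
W(t)=W(t_c)-(e^\delta-1)\Lambda(Q(t_c))+\Lambda(F_\delta),\qquad F_\delta:=(e^\delta-1)U+t_c\cN(U).
\]
Proposition~\ref{prop:linear} then gives
\begin{equation}\label{eq:W3}
\partial_\delta^3W=\kappa_0J(\partial_\delta^3F_\delta)+O\big(1+\|\partial_\delta^3F_\delta\|_*\big).
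\end{equation}
We evaluate this at a small point $\delta_0$. Below, $L$, $\tau$ and $\lambda=(\log L)/L$ are frozen at their values for $\delta_0$, while $\delta$ ranges over
\[
\mathcal S=\{|\delta_0|/4<|\delta|<4|\delta_0|,\ |\arg\delta|<\varphi_0\}.
\]
By Lemma~\ref{lem:Delta}, we have $\|F_\delta\|\lesssim\tau^3$ on $\mathcal S$.

Our precise estimates are only available for $\delta\in\HH$, and we extend them by interpolation. Let $f$ be holomorphic on $\mathcal S$, bounded by $M_1$ on $\mathcal S$ and by $M_0\leq M_1$ on $\mathcal S\cap\HH$. The two-constants theorem \cite[Theorem 4.3.7]{Ransford} and Cauchy's estimate show that
\begin{equation}\label{eq:two}
|f'''(\delta_0)|\lesssim|\delta_0|^{-3}M_0^{19/20}M_1^{1/20}\qquad\text{if }|\arg\delta_0|\leq\varphi_1,
\end{equation}
where $\varphi_1>\pi/2$ depends only on $\varphi_0$. We assume $|\arg\delta_0|\leq\varphi_1$ from now on.

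\emph{Step 1: a general bound.} Let $\delta\in\mathcal S\cap\HH$, and take a point of $\mathbb D$ with $d\geq|\delta_0|^{1/2}$. Positivity of the coefficients of $Q$ and \eqref{eq:Qdot} give
\[
|U|+|\delta\dot Q|\lesssim|\delta|d^{-1/2},\qquad|U-\delta\dot Q|\lesssim L|\delta|^2d^{-5/2}.
\]
The same bounds hold after applying $\Delta_x$ or $\Delta_y$. So $F_\delta-\delta^2(\dot Q+t_c\cN(\dot Q))$ is $O(L|\delta|^3d^{-3})$ on $\mathcal S\cap\HH$. It is $O(|\delta|^{3/2})$ on $\mathcal S$. We apply \eqref{eq:two}, and for smaller $d$ we use $\|F_\delta\|\lesssim\tau^3$ directly. At $\delta_0$, we obtain throughout $\mathbb D$
\[
|\partial_\delta^3F_\delta|\lesssim L|\delta_0|^{-3/2}\min(1,|\delta_0|/d^2).
\]
The error term in \eqref{eq:W3} is therefore $O(L|\delta_0|^{-5/6})$. Put $v_1=L^4|\delta_0|^{1/2}$. The range $|v|>v_1$ contributes $O(|\delta_0|^{-1}L^{-3})$ to $J(\partial_\delta^3F_\delta)$. Both quantities are $o(|\delta_0|^{-1}L^{-2})$.

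\emph{Step 2: the range $|v|\leq v_1$.} Let $\delta\in\mathcal S\cap\HH$, $\xi=Z(iv)$ and $\eta_v=\eta(\xi)$. We now write
\[
h=\Big(v^2+\frac{\pi\gamma\delta}L\Big)^{1/2},\qquad z_0=h-|v|,\qquad P=(|v|-h)^2(|v|+2h)=|v|^3-3|v|h^2+2h^3.
\]
Then $|h|\asymp|v|+\tau$, $\Re h\geq|v|$ and $|z_0|\asymp\tau^2/|h|$.

Consider points $\eta_v+z\in\HH$ with $z=O(h)$. There $r\lesssim L|h|\lesssim L^5|\delta|^{1/2}$, so $\ell(r)=L(1+O(\lambda))$. We know that $\Psi_\eta(\xi,\eta_v,0)=0$ and that $\xi+\eta_v=|v|+O(|v|^{2-\eps})$. By \eqref{eq:m} and Proposition~\ref{prop:glue}, the derivative of $\eta^2m_2(\eta)$ is $O(|h|/L)$ at these points. Hence \eqref{eq:grad} and Lemma~\ref{lem:near}(i), with $\omega=12$, give
\begin{equation}\label{eq:fine}
\Psi_\eta(\xi,\eta_v+z,\delta)=3\big((|v|+z)^2-h^2\big)+O(\lambda\tau^2+|zh|/L).
\end{equation}

We have $\Re\xi=|v|/2$ and $\Im\xi=v(\ell(v)+c_0)/\pi$, so $h(\Im\xi,\delta)\sim h$. By Lemma~\ref{lem:near}(ii) and Rouch\'e's theorem, $K(\xi,\cdot,\delta)$ has a zero $\eta_v+z_*\in\HH$ with $|v|+z_*\sim h$. The left side of \eqref{eq:fine} vanishes at $z_*$, whence $z_*=z_0(1+O(\lambda))$. Integrating \eqref{eq:fine} from $z_*$ to $0$ yields
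\[
\Psi(\xi,\eta_v,\delta)=P+O(\lambda\tau^4/|h|).
\]

The series $U(x,0)$ and $U(0,y)$ are $O(\delta)$ in $\cA$. At the point $(\xi,\eta_v)$, the kernel vanishes for $t=t_c$. So at this point
\[
K(t)=2t_c\frac{1+x}x\,U+O(\delta),\qquad \cN(U)=\frac{1+x}x\,U^2+O(|\delta|\tau^{3/2}).
\]
With $\kappa_1=x_c/(4t_c(1+x_c))$, it follows that
\[
F_\delta[iv]=\kappa_1\Psi(\xi,\eta_v,\delta)+O(|\delta|^{7/4})=\kappa_1P+O(\lambda\tau^4/|h|).
\]

\emph{Step 3: conclusion.} The function
\[
f(\delta)=\int_{-v_1}^{v_1}\big(F_\delta[iv]-\kappa_1P\big)\,dv
\]
is holomorphic on $\mathcal S$. By Step 2, it is $O(\lambda\tau^4\log L)=O(\tau^4L^{-9/10})$ on $\mathcal S\cap\HH$. On all of $\mathcal S$, both terms of the integrand are $O(\tau^3)$, so $f=O(\tau^4L^{9/2})$. By \eqref{eq:two}, $f'''(\delta_0)=o(\tau^4|\delta_0|^{-3})=o(|\delta_0|^{-1}L^{-2})$. Finally, since $v_1/\tau\to\infty$, we have at $\delta_0$
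\[
\int_{-v_1}^{v_1}\partial_\delta^3P\,dv=-\frac34\Big(\frac{\pi\gamma}L\Big)^3\int_{-v_1}^{v_1}\frac{dv}{h^3}\sim-\frac{3\pi^2\gamma^2}{2\delta_0L^2}.
\]
Substitute this in \eqref{eq:W3}, and recall that $t\partial_t=-\partial_\delta$ and $2L=\log(1/|\delta_0|)$. We obtain Proposition~\ref{prop:sing}, with $C=6\pi^2\kappa_0\kappa_1\gamma^2$.\qed

\section{The critical random walk and related facts}\label{sec:walk}

This section proves Proposition~\ref{prop:cube}, using only the material that precedes it. We write $x=x_ce^{-\theta_1}$, $y=y_ce^{-\theta_2}$ and
\[
\psi(\theta)=\E e^{-\theta_1X-\theta_2Y}-1 .
\]
For real $\theta_1,\theta_2\geq0$, this function is convex, and it is non-negative by Lemma~\ref{lem:crit}.

\subsection{Regularity at the corner}

\begin{lem}\label{lem:C3}
At $t=t_c$, the numbers $A_{xxx}(x_c)$ and $B_{yyy}(y_c)$ are finite, and the step is centred. There is a real cubic form $\mathcal C$ such that $\psi^2=\mathcal C(\theta)+o(|\theta|^3)$ in $\HH^2$.
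\end{lem}

\begin{proof}
Let $t\uparrow t_c$, and let $(x_t,y_t)$ minimize $S(t,\cdot,\cdot)$. At this point $S<1$ and $\nabla S=0$. The exponents in $S$ are at least $-1$, so $\sum(|i|+|j|)x_t^iy_t^j[x^iy^j]S\leq4$. Hence $Q_x$ and $Q_y$ stay bounded at $(t,x_t,y_t)$. The terms of our series converge individually to their critical values. By uniform integrability, $A(t,x_t)\to A_c$ and $B(t,y_t)\to B_c$. In particular $\Phi_A\to\Phi_{A,c}>0$.

By \eqref{eq:square}, $\Psi_{xx}-\Phi_AA_{xx}$ is a continuous function of $t,x,y,A,B,A_x$. At $(x_t,y_t)$, the function $\Psi=K^2$ has a local maximum, so $\Psi_x=0$ and $\Psi_{xx}\leq0$. Thus $A_{xx}(t,x_t)$ is bounded, and $A_x(t,x_t)$ converges to its critical value. By Fatou's lemma, $A_{xx}$ is finite at the critical point, where $\Psi_x=0$ and $\Psi_{xx}\leq0$. Since $\Psi\geq0$, in fact $\Psi_{xx}=0$ there.

Let $x_t^-<x_t$ be the left endpoint of the interval $\{x:S(t,x,y_t)<1\}$. By Lemma~\ref{lem:crit}, $x_t^-\to x_c$. At $(x_t^-,y_t)$ we have $K=0$, so $\Psi_{xx}=2K_x^2\geq0$. Hence $\Psi_{xxx}(\cdot,y_t)\leq0$ somewhere in $[x_t^-,x_t]$. On this interval $\Psi_{xxx}-\Phi_AA_{xxx}$ is bounded, and $\Phi_A\to\Phi_{A,c}$ uniformly. Another application of Fatou's lemma gives $A_{xxx}(t_c,x_c)<\infty$. The argument for $B$ is the same.

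So $\Psi$ is of class $C^3$ at $t=t_c$, and $\psi=O(|\theta|^{3/2})$ on the two positive axes. This forces $\E X=\E Y=0$. By convexity, the same bound holds on the whole positive quadrant. The Taylor expansion of $\Psi$ therefore has no terms of degree below three.
\end{proof}

\subsection{Variance of the step}

\begin{lem}\label{lem:variance}
We have $\E[X^2+Y^2]=\infty$.
\end{lem}

\begin{proof}
Assume the contrary.

\emph{Step 1: the correlation of $X$ and $Y$ is greater than $-1/\sqrt2$.} The factorization
\[
S=t(1+x)\Big(2+2y+\frac1y+\frac{2Q-A-B}x\Big)
\]
shows that $X=X_0+X'$, where $X_0$ is a Bernoulli variable of mean $a=x_c/(1+x_c)$, independent of $(X',Y)$. Let $a'=\PP(X'=-1)$. As $\E X'=-a$, we have $a'\geq a$ and $\E X'^2\geq2a'-a$. Therefore
\[
\Var X\geq2a'-2a^2\geq\frac{2a'}{1+x_c}.
\]
The series $Q/(1+x)$ has non-negative coefficients, so $[y^j]Q(x_c,y)\geq(1+x_c)[y^j]B$. It follows that $\PP(X'=-1\mid Y=j)\leq1/(1+2x_c)$ for $j\geq1$. Moreover $X'=-1$ implies $Y\geq1$, and $Y=-1$ implies $X'=0$. Hence $\E XY=\E X'Y\geq-\E[Y;X'=-1]$. By the Cauchy--Schwarz inequality,
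\[
\E[Y;X'=-1]^2\leq\frac{a'\Var Y}{1+2x_c}<\frac12\Var X\Var Y .
\]

\emph{Step 2: a lower bound on the coefficients.} We use the classical comparison with an explicit function in a cone. Apply a linear map that turns the covariance matrix of the step into the identity. By Step 1, the quadrant becomes a wedge of angle $\arccos(-\operatorname{corr}(X,Y))>\pi/4$. Let $(|z|,\phi)$ be polar coordinates, with $\phi=0$ on the bisector. For small $c>0$, the function
\[
f(z)=|z|^{-4}(\cos4\phi+c)
\]
is positive on an open sector $\mathcal W$ around the bisector, and negative just outside it. The sector lies strictly inside the wedge, and the Laplacian of $f$ is $16c|z|^{-6}$. Put $f^+=f\mathbf 1_{\mathcal W}$.

Write $s_v$ for the law of the step. For a lattice point $z=(i,j)$ of the quadrant, put $\varpi_z=x_c^iy_c^j[x^iy^j]Q(t_c)$. These numbers are summable, and they are all positive by \eqref{eq:main}. Fix a small $\kappa>0$. We claim that for all $z\in\mathcal W$ with $|z|$ large,
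\begin{equation}\label{eq:compare}
\varpi_z\geq\sum_{|v|\leq\kappa|z|}s_v\varpi_{z-v},\qquad f^+(z)<\sum_{|v|\leq\kappa|z|}s_vf^+(z-v).
\end{equation}

For the first inequality, extract the coefficient at $z$ in \eqref{eq:main}. In the product $u(Q-A)(Q-B)$, keep only the terms in which $u(Q-A)$ or $u(Q-B)$ contributes an exponent $v$ with $|v|\leq\kappa|z|$. These two families are disjoint, and $z-v$ lies off the axes. Together with the linear terms, they give the stated sum.

For the second inequality, note that $f^+(z-v)\geq f(z-v)$. The step is centred and has finite variance. So the truncation removes a mass $o(|z|^{-2})$, creates a mean $o(|z|^{-1})$, and leaves a third moment $o(|z|)$. By Taylor's formula, $\sum_{|v|\leq\kappa|z|}s_vf(z-v)=f(z)+(8c+o(1))|z|^{-6}$.

Choose $c'>0$ such that $\varpi_z\geq c'f^+(z)$ at the finitely many lattice points of $\mathcal W$ where \eqref{eq:compare} may fail. The function $\varpi-c'f^+$ tends to $0$ at infinity, and by \eqref{eq:compare} it cannot have a negative minimum. So $\varpi\geq c'f^+$, and $\sum_{z\in\mathcal W}|z|^2\varpi_z=\infty$. But the term $q$ of $S$ gives $s_{(i-1,j)}\geq(t_c/x_c)\varpi_{(i,j)}$ for $j\geq1$. The variance is therefore infinite, a contradiction.
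\end{proof}

\subsection{Proof of Proposition~\ref{prop:cube}}
By Lemma~\ref{lem:C3}, it remains to show that $\mathcal C=(c_1\theta_1+c_2\theta_2)^3$ with $c_1,c_2>0$.

We first prove that $\mathcal C$ contains a mixed monomial. The derivative $\Psi_{\theta_1\theta_2}$ involves only $A$, $B$ and their first derivatives, so it is of class $C^2$. If $\mathcal C$ had no mixed monomial, this derivative would be $O(|\theta|^2)$, and
\begin{equation}\label{eq:split}
\psi(\theta)^2=\psi(\theta_1,0)^2+\psi(0,\theta_2)^2+O(\theta_1\theta_2|\theta|^2).
\end{equation}
For small $\rho>0$, choose $\theta_1,\theta_2>0$ with $\psi(\theta_1,0)=\psi(0,\theta_2)=\rho$. We have $2\psi(\theta_1,0)/\theta_1^2\to\E X^2\in(0,\infty]$, and similarly for $Y$. By Lemma~\ref{lem:variance}, it follows that $|\theta|^2=O(\rho)$ and $\theta_1\theta_2=o(\rho)$. Then \eqref{eq:split} gives $\psi(\theta)\sim\sqrt2\,\rho$. However,
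\[
\psi(\theta)=2\rho+\E\big[(1-e^{-\theta_1X})(1-e^{-\theta_2Y})\big]\geq2\rho-O(\theta_1\theta_2),
\]
because the product is negative only when $X=-1$ or $Y=-1$. This is a contradiction. In particular $\mathcal C\neq0$.

By Montel's theorem, $\rho^{-3/2}\psi(\rho\theta)$ converges along a sequence $\rho\to0$ to a holomorphic square root of $\mathcal C$ on the interior of $\HH^2$. This root is non-negative and convex on the positive quadrant.

Factor $\mathcal C$ into three complex linear forms. A factor that vanishes somewhere in the interior of $\HH^2$ must have even multiplicity. It is then a double factor, hence real up to a constant, with coefficients of opposite signs. The root would change sign in the positive quadrant, which is impossible. Since $\theta_1/\theta_2$ takes every value outside $(-\infty,0]$ in the interior of $\HH^2$, we conclude that $\mathcal C$ is a product of three linear forms with non-negative coefficients.

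Suppose that these forms are not all proportional. Then $\log\mathcal C$ is strictly concave along the tangent to a level curve in the open quadrant, and has a strict local maximum at the point of tangency. This contradicts the convexity of $\sqrt{\mathcal C}$. So $\mathcal C=(c_1\theta_1+c_2\theta_2)^3$ with $c_1,c_2\geq0$, and the presence of a mixed monomial gives $c_1c_2>0$.\qed

\begin{thebibliography}{99}

\bibitem{BBMR} O.~Bernardi, M.~Bousquet-M\'elou and K.~Raschel, Counting quadrant walks via Tutte's invariant method, \emph{Comb. Theory} 1 (2021), Paper 3.

\bibitem{BGT} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem{Bona} M.~B\'ona, Stack words and a bound for 3-stack sortable permutations, arXiv:1903.04113.

\bibitem{BRS} A.~Bostan, K.~Raschel and B.~Salvy, Non-D-finite excursions in the quarter plane, \emph{J. Combin. Theory Ser. A} 121 (2014), 45--63.

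\bibitem{BMC} M.~Bousquet-M\'elou and J.~Courtiel, Spanning forests in regular planar maps, \emph{J. Combin. Theory Ser. A} 135 (2015), 1--59.

\bibitem{BMJ} M.~Bousquet-M\'elou and A.~Jehanne, Polynomial equations with one catalytic variable, algebraic series and map enumeration, \emph{J. Combin. Theory Ser. B} 96 (2006), 623--672.

\bibitem{Brown} W.~G. Brown, On the existence of square roots in certain rings of power series, \emph{Math. Ann.} 158 (1965), 82--89.

\bibitem{CB} J.~W. Cohen and O.~J. Boxma, \emph{Boundary Value Problems in Queueing System Analysis}, North-Holland, 1983.

\bibitem{CC} A.~Contat and N.~Curien, Universality for catalytic equations and fully parked trees, arXiv:2503.17348.

\bibitem{D17} C.~Defant, Preimages under the stack-sorting algorithm, \emph{Graphs Combin.} 33 (2017), 103--122.

\bibitem{D20} C.~Defant, Counting 3-stack-sortable permutations, \emph{J. Combin. Theory Ser. A} 172 (2020), 105209.

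\bibitem{DEG} C.~Defant, A.~Elvey Price and A.~J. Guttmann, Asymptotics of 3-stack-sortable permutations, \emph{Electron. J. Combin.} 28(2) (2021), P2.49. Numbering as in arXiv:2009.10439.

\bibitem{DNY} M.~Drmota, M.~Noy and G.-R. Yu, Universal singular exponents in catalytic variable equations, \emph{J. Combin. Theory Ser. A} 185 (2022), 105522.

\bibitem{FIM} G.~Fayolle, R.~Iasnogorodski and V.~Malyshev, \emph{Random Walks in the Quarter-Plane}, Springer, 1999.

\bibitem{FS} P.~Flajolet and R.~Sedgewick, \emph{Analytic Combinatorics}, Cambridge University Press, 2009.

\bibitem{FR} S.~Franceschi and K.~Raschel, Tutte's invariant approach for Brownian motion reflected in the quadrant, \emph{ESAIM Probab. Stat.} 21 (2017), 220--234.

\bibitem{Knuth} D.~E. Knuth, \emph{The Art of Computer Programming}, Vol.~1, Addison-Wesley, 1968.

\bibitem{Ransford} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

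\bibitem{Tutte} W.~T. Tutte, Chromatic sums revisited, \emph{Aequationes Math.} 50 (1995), 95--134.

\bibitem{West} J.~West, \emph{Permutations with Forbidden Subsequences and Stack-Sortable Permutations}, PhD thesis, MIT, 1990.

\bibitem{Zeil} D.~Zeilberger, A proof of Julian West's conjecture that the number of two-stack-sortable permutations of length $n$ is $2(3n)!/((n+1)!(2n+1)!)$, \emph{Discrete Math.} 102 (1992), 85--93.

\end{thebibliography}

\end{document}
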